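\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\LE}{{\rm LE}}
\newcommand{\BE}{{\rm BE}}
\newcommand{\Es}{{\rm Es}}
\newcommand{\QL}{{\rm QL}}
\newcommand{\DD}{\mathbb D}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\tr}{\mathsf t}

\begin{document}
\title{\bf\large Three-dimensional loop-erased random walk in the natural parametrization:\\ universality under finite variance, with a rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li and Shiraishi proved that the loop-erasure of simple random walk on $\ZZ^3$ converges in the natural parametrization. We prove this for every irreducible walk on a three-dimensional lattice with mean zero and finite variance, in every bounded domain satisfying an exterior cone condition. No symmetry is assumed. Once the covariance is normalized, the limit and the growth exponent do not depend on the walk. We also bound the Prokhorov distance to the limit. In the ball it decays polynomially if and only if the steps have a moment of order greater than two. This rate is new for simple random walk as well.
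\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Introduction and main results}
By Donsker's theorem, a centered random walk of finite variance forgets its step distribution in the scaling limit, both in its shape and in its clock. This paper proves the corresponding statement for loop-erased random walk (LERW) in three dimensions. It is not a consequence of Donsker's theorem. Loop-erasure is a discontinuous operation, and the surviving steps, which define the clock, are a vanishing fraction of all steps.

The model goes back to Lawler \cite{Law80}. In the plane the limit is ${\rm SLE}_2$ \cite{LSW}, convergence holds in the natural parametrization \cite{LVik}, and a rate is known in the capacity parametrization \cite{JV}. For simple random walk (SRW) on $\ZZ^3$, Kozma \cite{Koz} proved convergence of the trace. The limit is a simple curve \cite{SS}, and the length has a growth exponent $\beta\in(1,5/3]$ \cite{Shi}. Li and Shiraishi \cite{LS} proved convergence in the natural parametrization, in the ball and in the whole space. Hern\'andez-Torres, Li and Shiraishi \cite{HTLS} showed that the time scale is a pure power and identified the clock with Minkowski content. In \cite[Remark 1.5]{LS} it is asked whether this convergence is universal, and under what assumptions.

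The closest earlier work on universality is that of Cai, Croydon, Li and Shiraishi \cite{CCLS}, which builds on \cite{Cai}. It covers a large class of reversible networks with at most polylogarithmic jumps, and gives convergence modulo reparametrization. Its authors point out that this does not identify the discrete growth exponent, and that their method does not directly give a polynomial rate in the Prokhorov metric \cite[Remark 1.6]{CCLS}. The polynomial estimate of \cite{Koz} concerns hitting probabilities of the trace.

We now state our results. Let $\Lambda\subset\RR^3$ be a lattice. Let $S$ be a random walk from $0$ whose steps have the law $p$ of a vector $\xi$, and assume that
\begin{equation}\label{hyp}
\text{the support of $p$ generates $\Lambda$},\qquad E\xi=0,\qquad {\rm Cov}(\xi)=\tfrac13 I .
\end{equation}
Every irreducible centered walk on $\ZZ^3$ of finite variance has this form after a linear change of coordinates. Put
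$$\theta(R)=E\big[|\xi|^2\min\{1,|\xi|/R\}\big].$$
This tends to $0$ as $R\to\infty$, and equals $1/R$ for SRW.

Throughout, $D$ is a bounded domain containing $0$ and satisfying a uniform exterior cone condition, and $\DD$ is the unit ball. Let $\gamma_R^D$ be the loop-erasure of $R^{-1}S$ stopped on leaving $D$. Let $\ell(R)$ be the expected number of steps of $\gamma_R^\DD$. With linear interpolation, set
$$\eta_R^D(t)=\gamma_R^D(\ell(R)t).$$
As in \cite{LS}, the distance between curves $\eta,\eta'$ of durations $t,t'$ is $|t-t'|+\max_{0\le s\le1}|\eta(st)-\eta'(st')|$. We write $d_P$ for the associated Prokhorov distance between laws.

\begin{thm}\label{main}
There are a random curve $\eta^D$ and an exponent $c>0$, both depending only on $D$, such that for every walk satisfying \eqref{hyp},
$$d_P(\eta^D_R,\eta^D)\le C(p,D)\,\theta(R)^c\qquad(R\ge1).$$
Up to a constant change of speed, $\eta^\DD$ is the curve constructed in \cite{LS}.
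\end{thm}

The next theorem describes the time scale.

\begin{thm}\label{length}
There are absolute constants $c,K>0$ such that, under \eqref{hyp} and uniformly in $\lambda\in[1,2]$,
\begin{equation}\label{ratio}
\ell(\lambda R)/\ell(R)=\lambda^\beta+O(\theta(R)^c).
\end{equation}
In particular $\ell$ is regularly varying with index $\beta$. If $E[|\xi|^2\log^K(2+|\xi|)]<\infty$, then $\ell(R)\sim c_pR^\beta$ with $c_p\in(0,\infty)$. If $E|\xi|^{2+u}<\infty$ with $u\in(0,1]$, then $\ell(R)=c_pR^\beta(1+O(R^{-cu}))$.
\end{thm}

\begin{cor}\label{iff}
Under \eqref{hyp}, $d_P(\eta_R^\DD,\eta^\DD)=O(R^{-c})$ for some $c>0$ if and only if $E|\xi|^{2+u}<\infty$ for some $u>0$.
\end{cor}

\begin{thm}\label{infinite}
Under \eqref{hyp}, the curves $t\mapsto R^{-1}\LE(S[0,\infty))(\ell(R)t)$ converge in law, locally uniformly, to the same limit as for SRW.
\end{thm}

\begin{rem}
1) Under finite variance alone we do not prove that the slowly varying function $\ell(R)/R^\beta$ converges. For that we need the logarithmic moment in Theorem \ref{length}. The exponents $c$ are not optimized.

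2) The random environments of \cite{CCLS} are not treated here. On the other hand, \eqref{hyp} allows non-reversible walks and jumps of almost macroscopic size.
\end{rem}

\subsection{A few words on the proof}
We compare $S$ with SRW through \emph{hybrid chains}, which follow one walk in some regions and the other elsewhere. The first step is a locality theorem, Proposition \ref{local}. It says that the exact list of vertices which the LERW visits in a region has almost the same law, in total variation, whichever walk is used away from that region. The random interpolation behind it, Lemma \ref{outer}, and the route from hittability to quasi-loops are adapted from Kozma \cite{Koz}. Hittability comes from the exchange argument of Lyons, Peres and Schramm \cite{LPS}.

By locality, the length of the general LERW in a tiny cube may be computed in a chain which is SRW around that cube. Its conditional mean is then a local functional of the loop-erasure of SRW. Lawler's theorem on the two-sided LERW \cite{Law2} makes all such functionals proportional in mean. This gives the key estimate, Proposition \ref{key}: given the path outside a small cube, the expected lengths inside it for the two walks differ by a fixed factor. No separation lemma for the general walk is needed.

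We then exchange the walks one cube at a time, as in Lindeberg's proof of the central limit theorem. Up to a small error, the change in length is the sum of a forward and a backward martingale. Crude second moment bounds therefore take the place of the sharp two-point estimate of \cite{LS}.

Section \ref{s2} collects background and Section \ref{s3} proves the moment bounds. Hybrid chains are introduced in Section \ref{s4}, and locality is proved in Section \ref{s5}. Section \ref{s6} contains the key estimate. The main results are deduced in Sections \ref{s7} and \ref{s8}.

\section{Notation and background}\label{s2}
\subsection{General notation}
$B(x,s)$ is the open ball. Constants in exponents never depend on $p$. Multiplicative constants, and how large $R$ must be, may depend on $p$ and $D$. For small $s,t>0$, we write $s\ll t$ if $s\le t^K$, where $K$ is a sufficiently large constant, depending on $D$ and on exponents chosen earlier.

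For a path $\gamma$, $\gamma|_W$ is the ordered list of its vertices in $W$. A \emph{matching} of two paths is a sequence of pairs of indices, from the first pair to the last, in which each index increases by $0$ or $1$ at each step. We write $d_F(\gamma,\gamma')\le s$ if some matching pairs only vertices within distance $s$.

We say that $\gamma$ has an $(s,s')$-\emph{quasi-loop} at $x$ if it visits $B(x,s)$, leaves $B(x,s')$ and visits $B(x,s)$ again. This event is denoted by $\QL(x;s,s')$.

If $\gamma$ meets a set $B$, its \emph{middle part} runs from its first to its last vertex in $B$. Its \emph{outer part} $\omega_B(\gamma)$ is the pair of remaining pieces. If $\gamma$ misses $B$, put $\omega_B(\gamma)=\gamma$.

\subsection{Loop-erasure of a Markov chain}
The following facts do not need reversibility; see \cite{LawL}. Let $p(\zeta)$ be the product of the transition probabilities along $\zeta$. The paths in a set $A$ with loop-erasure $\zeta$ have total weight
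\begin{equation}\label{weight}
p(\zeta)F_A(\zeta),\qquad\text{and}\qquad F_A(\zeta\cup\zeta')=F_A(\zeta)F_{A\setminus\zeta}(\zeta').
\end{equation}
Here $\log F_A(\zeta)$ is the loop measure of the loops in $A$ that meet $\zeta$. We omit $A$ when it is the whole lattice. Given an initial segment of a LERW, the rest is the loop-erasure of the chain conditioned to avoid that segment.

The \emph{backward erasure} $\BE(X)$ is found by starting at the last vertex of $X$ and repeatedly passing from a vertex to the one preceding its first visit. It also has the weights \eqref{weight}. Let $\gamma=\BE(X[0,T])$ and let $\phi_i$ be the time of the first visit to $\gamma(i)$. Then $\phi_i$ increases with $i$, and
\begin{equation}\label{back}
\BE(X[t,T])\text{ ends with }\gamma(i),\gamma(i+1),\dots\quad\text{whenever }t\le\phi_i .
\end{equation}
Below, $T$ is the exit time from the domain.

\begin{lem}\label{outer}
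Replace each maximal run of $X[0,T]$ inside $B$ by a single symbol. Some deterministic function of this collapsed sequence, the same for all chains, has the law of $\omega_B(\LE(X[0,T]))$.
\end{lem}
\begin{proof}
In the loop-erasure, each vertex is followed by the state occupied after the last visit to it. So the piece before the first visit to $B$ can be read from the collapsed sequence. Given this piece, the rest of $X$ is a chain conditioned to avoid it, and we may erase that rest backwards without changing the law. The piece after the last visit to $B$ can then also be read from the collapsed sequence.
\end{proof}

\begin{lem}\label{last}
Let $B\subset B'$, and let $\sigma_1<\sigma_2<\cdots$ be the successive entrance times to $B$ separated by exits from $B'$. Suppose $\gamma=\BE(X[0,T])$ meets $B$. Then for some $l$ with $\sigma_l\le T$, the part of $\BE(X[\sigma_l,T])$ from its first exit from $B'$ onwards belongs to the part of $\gamma$ after its last visit to $B$.
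\end{lem}
\begin{proof}
Let $\gamma(i)$ be that last visit, and take the last $\sigma_l\le\phi_i$. Then $X[\sigma_l,\phi_i]\subset B'$, and \eqref{back} applies.
\end{proof}

\subsection{Results from the literature}
Write $\hat S$ for a walk with steps $-\xi$, $\hat p$ for its weights, and $\ell_0$ for the function $\ell$ of SRW.

\smallskip\noindent{\bf (K1)} The Green's function of $S$ is asymptotic to $c/|x|$ \cite[P26.1]{Spi}. Hence, for $\rho\ge1$, the walk from $z$ spends expected time at most $C\rho^2$ in $B(0,\rho)$ and hits this ball with probability at most $C\rho/|z|$. If $|z|\ge2\rho>0$, it avoids the ball with probability at least $c$. The same holds for $\hat S$.

\smallskip\noindent{\bf (K2)} For SRW, $\ell_0(N)\sim cN^\beta$ \cite{HTLS}. The escape probability $e(\rho)$ defined in \eqref{edef} below is of order $\rho^{\beta-2}$; see \cite{LS1} and \cite[Section 3.3]{LS}.

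\smallskip\noindent{\bf (K3)} For SRW there is $K$ such that, with probability at least $1-Cs^4$, every subpath of $\gamma_N^\DD$ of diameter at least $s$ has at least $s^KN^\beta$ steps \cite[Proposition 3.7]{LSH}.

\smallskip\noindent{\bf (K4)} \cite[Theorem 1]{Law2} There are $c>0$ and a law $\mathfrak p$ on two-sided simple paths through $0$ in $\ZZ^3$ with the following property. Let $A\supset B(0,n)$ be finite and simply connected, and let $\zeta$ be the loop-erasure of SRW in $A$ between distinct boundary points, with $P(0\in\zeta)>0$. For $n\ge Ck$ and every path $\pi\subset B(0,k)$ through $0$,
$$P(\pi\subset\zeta\mid0\in\zeta)=\mathfrak p(\pi)\big(1+O((k/n)^c)\big).$$
Here $\pi\subset\zeta$ means that $\pi$ is a subpath of $\zeta$, and $\mathfrak p(\pi)$ is the probability of this under $\mathfrak p$.

\smallskip\noindent{\bf (K5)} (Salisbury; see \cite[Section 3]{LPS}.) If independent Markov chains $X,Y$ intersect with probability $q>0$, there are weights $w\ge0$ such that $I=\sum_{m,n}w(m,n,X_m)1\{X_m=Y_n\}$ satisfies $0<EI<\infty$ and $(EI)^2\ge qE[I^2]/64$.

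\smallskip\noindent{\bf (K6)} Let $\xi_*<1$ be the Brownian intersection exponent in $\RR^3$. The separation lemma and the estimates following it in \cite[Section 3]{LVer} give this statement. Let $u,w_\pm$ be unit vectors with $\pm w_\pm\cdot u\ge e^{-1/15}$, and let $M$ be large. With probability at least $cM^{-\xi_*}$, independent Brownian motions from $w_\pm$, stopped at radius $M$, have the following properties. They are disjoint. Inside $B(0,2)$ they lie in $\{|z|>0.9,\ \pm z\cdot u>0\}$. Outside $B(0,0.7M)$ they lie in $\{\pm z\cdot u>0\}$. They end in $\{\pm z\cdot u\ge e^{-1/16}M\}$.

\section{Moment bounds for the occupation measure}\label{s3}
The proofs in this section take place on the unscaled lattice.

\subsection{Escape probabilities}
Let $\hat\gamma=\LE(\hat S[0,\infty))$ and let $\tau_\rho$ be its exit time from $B(0,\rho)$. Put
\begin{equation}\label{edef}
\Es(\pi)=P(S[1,\infty)\cap\pi=\emptyset),\qquad e(\rho)=E\big[\Es(\hat\gamma[0,\tau_\rho))\big].
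\end{equation}
The function $e$ is nonincreasing. With $\oplus$ denoting concatenation, \eqref{weight} gives
\begin{equation}\label{ilerw}
P\big(\hat\gamma[0,\tau_\rho)=\pi,\ \hat\gamma(\tau_\rho)=w\big)=\hat p(\pi\oplus w)F(\pi)\,P^w(\hat S\text{ avoids }\pi).
\end{equation}
Fix $a$ with $\max\{\xi_*,2-\beta\}<a<1$, and define
$$f(\rho)=\rho^ae(\rho),\qquad f^*(R)=\sup_{1\le\rho\le R}f(\rho),\qquad L_R(\rho)=\rho^{2-a}f^*(R),\qquad L(R)=L_R(R).$$
Thus $\rho^2e(\rho)\le CL_R(\rho)$ for $1\le\rho\le CR$. We use $L(R)$ as a provisional time scale. For SRW it is of order $R^\beta$. Call $R$ a \emph{record} if $f(R)\ge f^*(R)/2$.

\begin{lem}\label{records}
$f(\rho)\to\infty$. In particular there are arbitrarily large records.
\end{lem}
\begin{proof}
This is the usual transfer of an intersection exponent to random walks; compare \cite{CM}. Take $v\ne0$ with $p(v)>0$ and put $u=v/|v|$. With positive probability $S$ and $\hat S$ reach a large radius $\rho_0$ using only the steps $v$ and $-v$ respectively.

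Fix $M$. If $\rho_0$ is large, Donsker's theorem shows that from radius $M^k\rho_0$ to radius $M^{k+1}\rho_0$ the walks realize the event in (K6), with slightly relaxed constants, with conditional probability at least $cM^{-\xi_*}/2$. The half-space conditions keep pieces of the two walks from different stages disjoint. After $n$ stages, with probability at least $c$ neither walk returns to $B(0,M^n\rho_0/2)$. So $e(M^n\rho_0/2)\ge c'(cM^{-\xi_*}/2)^n$. Choose $M$ with $cM^{-\xi_*}/2>M^{-a}$.
\end{proof}

\subsection{Upper bounds}
\begin{prop}\label{mom}
Let $\nu$ give mass $1/L(R)$ to each vertex of $\gamma_R^D$ in $D$. For $s\ge1/R$,
$$E\nu(D)\le C,\qquad E\big[\nu\otimes\nu\{|x-y|\le s\}\big]\le Cs^{2-2a}.$$
The same holds for the vertices of $R^{-1}\LE(S[0,\infty))$ in $B(0,3)$.
\end{prop}
In particular $E\nu(D)^2\le C$. Also, summing over the cubes $Q$ of any grid of side $s$,
\begin{equation}\label{atoms}
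E\sum_Q\nu(Q)^2+E\sup_x\nu(B(x,s))^2\le Cs^{2-2a}.
\end{equation}
\begin{proof}
For a simple path $\zeta$ ending at $y$, let $\Es_\rho(\zeta)$ be the probability that $S[1,\infty)$, started at $y$, avoids the longest final segment of $\zeta$ inside $B(y,\rho)$.

\emph{Step 1.} For $1\le d\le CR$ we claim that
\begin{equation}\label{m1}
\sum_{\zeta:\,0\to B(0,Cd)}p(\zeta)F(\zeta)\Es_d(\zeta)\le CL_R(d).
\end{equation}
Reverse $\zeta$ and translate it to start at $0$. Suppose that it then ends in $A=\{2\rho\le|z|<4\rho\}$, with $\rho\ge1$ dyadic. Let $\pi$ be its part before leaving $B(0,\rho\wedge d)$ and $w$ the next vertex. The continuations have total weight equal to the expected time that $\hat S$ from $w$ spends in $A$ before hitting $\pi$. By (K1) this is at most $C\rho^2P^w(\hat S\text{ avoids }\pi)$. By \eqref{ilerw}, such paths contribute at most $C\rho^2e(\rho\wedge d)$. Endpoints in $B(0,2)$ contribute $O(1)$. Summing gives \eqref{m1}.

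\emph{Step 2.} Let $\rho\ge1$ be dyadic, and let $\rho_y$ be the minimum of $\rho$ and half the distance from $y$ to $\partial(RD)$. For any $z$ and any ball $A$ of radius $\rho'\in[\rho,CR]$ we claim that
\begin{equation}\label{m2}
E^z\sum_{t<T}1\{S_t\in A\}\,\Es_{\rho_{S_t}}\big(\BE(S[0,t])\big)\le C(\rho'/\rho)^2L_R(\rho).
\end{equation}
For dyadic $d\le\rho$, cover the points $y\in A$ with $d\le\rho_y<2d$ by grid cubes of side $d$. Fix a cube, and let $\sigma$ be the first time $S$ is within $d$ of it. If $S_t$ lies in the cube, then $\BE(S[0,t])$ and $\BE(S[\sigma,t])$ have the same final segment in $B(S_t,d)$. By \eqref{m1} the cube contributes at most $CP(\sigma<T)L_R(d)$. Points with $\rho_y<1$ can be included in the case $d=1$, using $\Es\le1$.

For $d=\rho$, the probabilities $P(\sigma<T)$ sum to at most $C(\rho'/\rho)^2$ by (K1). For $d<\rho$ they sum to at most $C$. Indeed, these cubes lie within $Cd$ of the boundary. By the cone condition and Donsker's theorem, a walk near one of them exits with probability at least $c$ before moving a distance $C'd$, and until then it approaches boundedly many cubes. Summing over $d$ gives \eqref{m2}.

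\emph{Step 3.} A LERW through $x$ has a first piece $\zeta^1$ ending at $x$. Its continuations have total weight $P^x(S[1,T]\cap\zeta^1=\emptyset)$. The walk must leave $B(x,2\rho_x)$, so by (K1) this weight is at most $C\Es_{\rho_x}(\zeta^1)$. Then \eqref{m2} with $\rho\asymp R$ gives the first moment bound.

Now count pairs of vertices $x$ before $y$ with $4\rho\le|x-y|<8\rho$. The path consists of $\zeta^1$, the erasure $\zeta^2$ of a walk from $x$ to $y$ avoiding $\zeta^1$, and a continuation of total weight at most $C\Es_{\rho_y}(\zeta^2)$. We may erase the middle walk backwards. Having done so, require it to avoid $\zeta^1$ only until it leaves $B(x,2\rho_x)$. This part has probability at most $C\Es_{\rho_x}(\zeta^1)$ and does not affect $\Es_{\rho_y}(\zeta^2)$.

By the Markov property and \eqref{m2}, the sum over $y$ and the rest of the middle walk is at most $CL_R(\rho)$. By \eqref{m2} again, the sum over $\zeta^1$ is at most $C(R/\rho)^2L_R(\rho)$. So the expected number of these pairs is at most
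$$C(R/\rho)^2L_R(\rho)^2=C(\rho/R)^{2-2a}L(R)^2.$$
Pairs at distance less than $4$ contribute at most $CE[T]\le CR^2$, which is within the bound for $\rho=1$. Sum over $\rho\le sR$. In the whole space the proof is the same, with $\rho_y=\rho$.
\end{proof}

\subsection{A lower bound}
\begin{lem}\label{lower}
If $R$ is a large record, then with probability at least $c$ the path $\LE(S[0,\infty))$ has at least $cL(R)$ vertices in $B(0,3R)$.
\end{lem}
\begin{proof}
Reversing initial segments shows that the expected number of these vertices is at least
$$I=\sum_{\zeta\subset B(0,3R),\ \zeta(0)=0}\hat p(\zeta)F(\zeta)\Es(\zeta).$$
By Proposition \ref{mom} and the Paley--Zygmund inequality, it suffices to prove $I\ge cL(R)$.

Let $\pi=\hat\gamma[0,\tau_R)$, $w=\hat\gamma(\tau_R)$ and $U=B(w,\kappa R)$, with $\kappa$ small. By \eqref{ilerw},
$$E[\Es(\pi);|w|\ge2R]\le P(|\xi|\ge R)\,I\le I/R^2.$$
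The continuations of $\pi\oplus w$ inside $U$ have total weight at least the expected exit time of $\hat S$ from $U\setminus\pi$, started at $w$. By Wald's identity this is at least $(\kappa R)^2P^w(\hat S\text{ avoids }\pi)$. Therefore
$$E[\Es(\pi\cup U);|w|<2R]\le I/(\kappa R)^2.$$

The difference $\Es(\pi)-\Es(\pi\cup U)$ is at most the probability that $S$ leaves $B(0,R/2)$ without returning to $\pi$ and hits $U$. If it leaves by a step shorter than $R/4$, (K1) bounds the expectation of this probability by $C\kappa e(R/4)$. Also by (K1), the expected time spent in $B(0,R/2)$ before returning to $\pi$ is at most $C\sum_{\rho\le R}\rho^2e(\rho)\le CL(R)$, the sum being dyadic. So longer steps contribute at most $CL(R)P(|\xi|\ge R/4)=o(L(R)/R^2)$. Altogether
$$\tfrac12L(R)\le R^2e(R)\le(1+\kappa^{-2})I+(C\kappa+o(1))L(R).$$
Take $\kappa$ small.
\end{proof}

\section{Hybrid chains}\label{s4}
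\subsection{Definition}
Fix a large $R$ and any $N\ge R$. All estimates will be uniform in $N$. Let $V$ be the disjoint union of the \emph{sheets} $V_1=R^{-1}\Lambda$ and $V_2=N^{-1}\ZZ^3$. The \emph{free walks} are $R^{-1}S$ on $V_1$, jumping at rate $R^2$, and SRW on $V_2$, jumping at rate $N^2$.

Put $\delta=\theta(R)^{c_0}$, with $c_0$ a small absolute constant, and note that $\theta(R)\ge c/R$. We use a standard quantitative form of Donsker's theorem. Each free walk can be coupled with a Brownian motion of covariance $I/3$ so that, outside probability $\delta^{100}$, they stay within $\delta^{100}/2$ until time $1/\delta$. (The generators differ by $O(\theta(R))$ on the unit ball of $C^3$. So increments over times at most $1$ are within Prokhorov distance $C\theta(R)^{1/4}$ of Gaussian ones. Couple them over intervals of length $\theta(R)^{1/8}$.) We suppress all jumps longer than $\delta^{100}$, which changes nothing when the coupling succeeds.

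A \emph{rule} is a map $\psi:V\to V$ with $|\psi(v)-v|\le\delta^{99}$ and the following property. There are $O(\delta^{-1/100})$ planes such that, on each component of the complement of their $\delta$-neighborhood, $\psi$ takes values in a single sheet. A rule has \emph{type $i$} on a set if it sends each state there to a nearest state of $V_i$, with a fixed convention for ties.

The \emph{hybrid chain} $X$ follows the free walk of its current sheet. In addition, at the rings of an independent Poisson clock of rate $\delta^{-2}$, it moves from $v$ to $\psi(v)$. Under $P_\psi$, $\gamma$ is the loop-erasure of $X$ from $\psi(0)$, where $0\in V_1$, until it leaves $D$. Path weights refer to the sequence of distinct consecutive states.

Apply the free coupling between successive rings. This gives a Brownian motion $\mathbf B$ such that, outside probability $O(\delta^{50})$,
\begin{align}
&|X_t-\mathbf B_t|\le\delta^{50}\quad\text{for }t\le1/\delta,\label{bm}\\
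&X_t\in V_i\quad\text{whenever }\delta\le t\le1/\delta\text{ and $\psi$ maps $B(X_t,\delta^{1/4})$ into }V_i.\label{sheet}
\end{align}
For \eqref{sheet}, note that with overwhelming probability every time interval of length $\delta$ contains a ring, and $X$ moves less than $\delta^{1/4}/2$ during it.

When working at lengths at least $\epsilon$, we call a quantity \emph{negligible} if it is $O(\delta^c\epsilon^{-C})$. We always assume $\delta\ll\epsilon$, so such a quantity is smaller than any prescribed power of $\epsilon$. By \eqref{bm}, Brownian estimates for hitting balls hold for $X$ up to negligible errors. So does the following consequence of the cone condition:
\begin{equation}\label{cone}
\text{from within $s$ of $\partial D$, the chain moves a distance $s'$ before time $T$ with probability}\le C(s/s')^c.
\end{equation}
All bounds below are uniform over rules.

\subsection{Basic estimates}
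\begin{lem}\label{basic}
Up to negligible errors, the following hold.
\begin{enumerate}
\item[(a)] For $t\in[\delta^{1/10},1]$, the laws of $X_t$ from $v$ and from $v'$ are within $C|v-v'|/\sqrt t$ in total variation.
\item[(b)] If $h:V\to[0,1]$ is harmonic in $B(x,2\rho)$, then $|h(v)-h(v')|\le C(|v-v'|/\rho)^{2/3}$ on $B(x,\rho)$.
\item[(c)] Two independent chains started in $B(x,w/2)$ and killed on leaving $B(x,w)$ visit a common state with probability at least an absolute constant.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Couple the two Brownian motions maximally at time $t-\delta^4$. Their common position is within $2\delta^{1/4}$ of the planes only with negligible probability. Otherwise \eqref{bm} and \eqref{sheet} put the chains on one sheet, within $2\delta^{50}$ of each other. A ring in the remaining time has probability $O(\delta^2)$. Write the difference of the positions in terms of finitely many steps that generate the lattice, and couple the Poisson numbers of these steps. This merges the free walks outside probability $C\delta^{50}/\delta^2$.

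(b) We have $h(v)=E^vh(X_t)+O(t/\rho^2)$, up to a negligible error. Use (a) with $t=(|v-v'|\rho^2)^{2/3}\vee\delta^{1/10}$.

(c) Put $d=\delta^2$ and cut $[w^2,2w^2]$ into time blocks of length $d^2$. Call a pair of blocks, one for each chain, \emph{close} if at their starting times the chains are on one sheet, are within distance $d$, and have not yet left $B(x,3w/4)$. By \eqref{bm}, \eqref{sheet} and the Gaussian density, the number of close pairs has mean at least $cw/d$. Its second moment is at most
$$C(w/d)\sum_{k,l\le(w/d)^2}(1+k+l)^{-3/2}\le C(w/d)^2.$$
The exceptional probability $O(\delta^{50})$ is harmless, since there are at most $\delta^{-8}$ pairs.

Consider two unscaled free walks with the same law, started within $\sqrt n$ of each other and run for a large time $n$. By the local central limit theorem, their number of intersections has mean at least $cv\sqrt n$ and second moment at most $Cv^2n$. Here $v$ is the covolume of the lattice and $c,C$ are absolute. A ring or an exit from $B(x,w)$ within a block is negligible. So a close pair of blocks intersects inside $B(x,w)$ with conditional probability at least $c$. Apply the second moment method to the number of such pairs.
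\end{proof}

\begin{lem}\label{onecell}
If $\psi$ and $\psi'$ agree outside $B(x,\epsilon)$, then the laws of $\omega_{B(x,4\epsilon)}(\gamma)$ under $P_\psi$ and $P_{\psi'}$ differ negligibly in total variation.
\end{lem}
\begin{proof}
Identify all states outside $D$ with one state $\dagger$, and let $U=D\cap B(x,3\epsilon)$. Let $h,h'$ be the probabilities that the two chains leave $U$ through a given set of states. Let $\Delta$ be the maximum of $|h(v)-h'(v')|$ over $v,v'\in B(x,\epsilon+\delta)$ with $|v-v'|\le\delta$.

Run the chains from $v,v'$ until they leave $D\cap B(x,2\epsilon)$. By \eqref{bm} and \eqref{cone}, the exit points can be coupled to lie within $\delta^c$ of each other, outside negligible probability. The values of $h$ at two such points differ negligibly. This follows from Lemma \ref{basic}(b) if they are farther than $\delta^{c'}$ from $D^c$, for a small $c'$. Otherwise both values are close to $h(\dagger)$ by \eqref{cone}.

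From outside $B(x,2\epsilon)$, the chains hit $B(x,\epsilon)$ before leaving $U$ with probability less than $1/2$. So $|h-h'|\le\Delta/2$ there. Thus $\Delta\le\Delta/2$ up to a negligible error, and $\Delta$ is negligible.

Now run the chains together, except that on each entrance to $B(x,\epsilon)$ we couple their exits from $U$ maximally. The expected number of these stages is bounded. If all succeed, the sequences collapsed in $B(x,4\epsilon)$ agree. Apply Lemma \ref{outer}.
\end{proof}

\section{Hittability, quasi-loops and locality}\label{s5}
\subsection{Hittability}
\begin{lem}\label{hit}
For $\kappa\in(0,1/2]$ there is $c_\kappa\in(0,1/2)$ such that, for every $x$ and every starting state, the following holds with probability at least $1-C\epsilon^4$. Suppose $\gamma$ meets $B(x,\epsilon)$, and let $\gamma^x$ be its part after the last visit. Then from every state in $B(x,\epsilon)$, an independent chain hits $\gamma^x\cup D^c$ before leaving $B(x,\epsilon^{1-\kappa})$ with probability at least $1-C\epsilon^{c_\kappa}$.
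\end{lem}
\begin{proof}
If $B(x,\epsilon^{1-\kappa/2})\not\subset D$, use \eqref{cone}. Otherwise let $m$ be a large integer and $\rho_k=m^{3k}\epsilon^{1-\kappa/4}$. Let $n$ be the last index with $2\rho_n\le\epsilon^{1-\kappa/2}$. Write $\tau(\rho)$ for the exit time of $\gamma$ from $B(x,\rho)$.

Apply Lemma \ref{last} with $B=B(x,\epsilon)$ and $B'=B(x,\rho_0)$. The expected number of entrances is bounded. So it suffices to let $\gamma$ start in $B(x,\epsilon)$ and to replace $\gamma^x$ by the part $\gamma^*$ of $\gamma$ from time $\tau(\rho_0)$ onwards.

\emph{One shell.} Fix $k<n$ and a state $v_k\in B(x,2\rho_k)$. Put $w=\rho_k/m$ and $\rho=\rho_k+jw$ with $0\le j<m$, and let $A=\gamma[\tau(\rho),\tau(\rho+w))$. We claim that, given $\gamma[0,\tau(\rho)]$, with probability at least an absolute constant $c_1$,
\begin{equation}\label{shell}
P^{v_k}\big(X\text{ hits $A$ before leaving }B(x,\rho_{k+1})\big)\ge c_1m^{-2}.
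\end{equation}

Let $h$ be the probability of leaving $D$ before hitting $\gamma[0,\tau(\rho))$. The rest of $\gamma$ is the erasure of the $h$-transformed chain. Run that chain until it leaves $B(x,\rho+w/2)$, at $y$ say. Call this piece $\pi$ and the continuation $X'$. Put $U=B(y,w/4)$.

On $B(y,w/3)$ we have $h\ge c/m$, by the Brownian probability of avoiding $B(x,\rho)$. By Lemma \ref{basic}(b) and \eqref{bm}, $h$ is a Poisson integral over $\partial B(y,w/3)$, up to a negligible error. So its values within distance $\delta$ of $U$ are comparable, with absolute constants. Let $Y'$ be an independent $h$-transformed chain from any $z\in B(y,w/8)$. By Lemma \ref{basic}(c), the chains $X',Y'$ killed on leaving $U$ intersect with probability at least $c$. Let $I$ be the weighted count that (K5) provides for these killed chains, indexed by their steps.

Suppose that $X'_i=Y'_l$ before the exits from $U$, and put $\zeta=\LE(\pi\oplus X'[0,i])\subset B(x,\rho+w)$. Given the pasts, the two unkilled futures are exchangeable. So with probability at least $1/2$, the earliest vertex of $\zeta$ visited by $Y'[l,\cdot]$ comes no later on $\zeta$ than the earliest one visited by $X'[i,\cdot]$. In that case $\zeta$ up to this vertex is never erased, and so $Y'$ hits $A$. Let $I'\le I$ count only such pairs $(i,l)$. Then $EI'\ge EI/2$, whence
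$$P(Y'\text{ hits }A)\ge(EI)^2/(4E[I^2])\ge c.$$

The untransformed chain from $v_k$ reaches $B(y,w/8)$ before leaving $B(x,10\rho_k)$ with probability at least $c/m$. Let $z$ have its conditional entrance law, which does not depend on $X'$. With probability at least $c$ over $X'$, the chain $Y'$ from this random $z$ hits $A$ with probability at least $c$. Removing the transform costs at most the factor $h(z)\ge c/m$. Finally, a return to $B(x,2\rho_k)$ after leaving $B(x,\rho_{k+1})$ has probability at most $Cm^{-3}$. This proves \eqref{shell} for large $m$.

\emph{Many shells.} Let $Y$ be an independent chain from a fixed $v\in B(x,\epsilon)$, and let $v_k$ be its exit state from $B(x,\rho_k)$. Call $k$ good if \eqref{shell} holds for one of its $m$ shells. Given $Y$, fewer than $n/2$ indices are good with probability at most $2^n(1-c_1)^{mn/2}$. This is at most $C\epsilon^5$ for large $m$, because $n\asymp\kappa\log(1/\epsilon)/\log m$.

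Let $q(v)$ be the probability, given $\gamma$, that $Y$ avoids $\gamma^*$ between its exits from $B(x,\rho_0)$ and $B(x,\rho_n)$. By Markov's inequality and the Markov property of $Y$, outside probability $C\epsilon^4$,
$$q(v)\le\epsilon+(1-c_1m^{-2})^{n/2}\le C\epsilon^c.$$
Since $q$ is harmonic in $B(x,\rho_0)$, Lemma \ref{basic}(b) extends a bound of this form to all of $B(x,\epsilon)$.
\end{proof}

\subsection{Quasi-loops}
\begin{prop}\label{ql}
There is $b>0$ such that $\int P_\psi(\QL(x;\epsilon,\epsilon^b))\,dx\le C\epsilon^{3+b}$.
\end{prop}
A quasi-loop at $x$ is also one at nearby points, with slightly different radii. So for $\epsilon\ll s$, the expected number of $(C\epsilon,s)$-quasi-loops at points of an $\epsilon$-grid is $O(\epsilon^b)$. So is the probability that there is one anywhere.
\begin{proof}
Put $s=\epsilon^b$, $u=s^3$ and $t_j=ju$, and take $\gamma=\BE(X[0,T])$. Outside probability $C\epsilon^4$, we have $T\le1/s$, and $X$ moves less than $s/20$ in each time interval of length $4u$ before $T$. We work on this event.

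For $t_j<T$, let $\gamma_j=\BE(X[t_j,T])$. Mark its first vertex, and successively each first vertex at distance at least $s/10$ from the previous mark. There are $O(s^{-4})$ values of $j$, and $O(s^{-4})$ marks for each.

Suppose that $\gamma$ has a quasi-loop at $x$. After visiting $B(x,\epsilon)$, it needs more than $4u$ units of the time of $X$ to reach distance $s/2$ from $x$. It then continues to distance $s$ before coming back. By \eqref{back}, there are $j\ge2$ and a final segment $A$ of $\gamma_j$, starting at a mark, such that
\begin{equation}\label{qlev}
A\text{ and }X[0,t_{j-2}]\text{ both meet }B(x,\epsilon),\qquad X[0,t_{j-1}]\text{ avoids }A\cup D^c.
\end{equation}
Put $\kappa=c_{1/2}/12$. The points $x$ at which Lemma \ref{hit} fails for $\gamma_j$, with parameter $1/2$ or $\kappa$, have expected volume $O(\epsilon^4)$. For a given $j$ and a given index of the mark, let $\mathcal V$ be the volume of the remaining points $x$ that satisfy \eqref{qlev}.

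First suppose that $\gamma_j$ is deterministic. If $\mathcal V>0$, then $X$ survives for time $u$ after first entering one of the relevant balls $B(x,\epsilon)$. Hence $P(\mathcal V>0)\le C\epsilon^{c_{1/2}}+C\epsilon/u$. Next divide time into rounds. A round starts on entering a relevant ball $B(x,\epsilon)$ and ends on leaving $B(x,\epsilon^{1-\kappa})$. It accounts for volume at most $C\epsilon^{3-3\kappa}$, and $X$ survives it with probability at most $1/2$. So $E\mathcal V^2\le C\epsilon^{6-6\kappa}$. By Cauchy--Schwarz, $E\mathcal V\le C\epsilon^{3+c_{1/2}/4}$.

It remains to remove the dependence between $\gamma_j$ and $X[0,t_{j-1}]$. Let $\mu$ be the law at time $u/2$ of the chain started next to a uniform point of a large ball containing $D$. Use \eqref{bm} for a time $u/2$ and then Lemma \ref{basic}(a). Up to a negligible error, this gives
$$E^vg(X_u)\le Cu^{-3/2}\mu(g)\qquad(v\in D,\ 0\le g\le1).$$
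So at the cost of a factor $Cu^{-3/2}$, we may replace $\gamma_j$ by an independent LERW started from $\mu$. Summing over $j$ and the marks bounds the integral by $Cs^{-13}\epsilon^{3+c_{1/2}/4}$. Take $b$ small.
\end{proof}

\subsection{The locality theorem}
We use an elementary observation. Take a union of cubes of side at most $2s$ that are more than $\delta$ apart, and two paths with steps at most $\delta$. Then
\begin{equation}\label{frechet}
\text{if the paths have the same nonempty restriction to the complement, then }d_F\le10s.
\end{equation}
Indeed, between consecutive vertices of the restriction, each path stays in one cube.

\begin{prop}\label{local}
Let $\delta\ll s$. Suppose that $\psi$ and $\psi'$ agree within distance $s$ of a set $W$, possibly empty. Then their LERWs can be coupled so that, with probability at least $1-Cs^{10}$,
$$\gamma|_W=\gamma'|_W\qquad\text{and}\qquad d_F(\gamma,\gamma')\le s.$$
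\end{prop}
\begin{proof}
We first obtain the equality alone. Take $\epsilon\ll s$. Consider the grid cubes of side $\epsilon$ that meet $D$ and in which the rules differ. In each of them independently, use $\psi'$ with probability $t$ and $\psi$ otherwise. For a function $0\le g\le1$, let $G(t)$ be the mean of $g(\gamma|_W)$.

Fix a cube, with center $x$. Off $\QL(x;4\epsilon,s/2)$, the list $\gamma|_W$ is the restriction to $W$ of $\omega_{B(x,4\epsilon)}(\gamma)$. By Lemma \ref{onecell}, switching this cube changes the mean by at most the sum of the two conditional probabilities of that quasi-loop, plus a negligible error. That sum is at most $1/(t(1-t))$ times the unconditional probability. Summing over cubes and using Proposition \ref{ql},
$$|G'(t)|\le C\epsilon^b/(t(1-t)).$$
There are $O(\epsilon^{-3})$ cubes, so $G$ varies by $O(\epsilon)$ on $[0,\epsilon^4]$ and on $[1-\epsilon^4,1]$. Hence $|G(1)-G(0)|\le C\epsilon^b\log(1/\epsilon)\le Cs^{10}$.

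For the full statement, take the grid cubes of side $s/100$ in which the rules differ, and split them into eight parity classes. Change the rule on one class at a time. By the first part, at each stage we can preserve the restriction of the path to the complement of the cubes of that class, each enlarged by $s/400$. This complement contains $W$. Apply \eqref{frechet} eight times.
\end{proof}

\section{The key first moment estimate}\label{s6}
\subsection{Setup and statement}
Fix scales
\begin{equation}\label{scales}
r\gg s_1\gg s_2\gg\dots\gg s_7\gg\epsilon\gg\delta,
\end{equation}
each a fixed power of $\theta(R)$. We choose the powers to be valid for $\DD$ as well as for $D$.

Let $\nu_1$ and $\nu_2$ be the counting measures of $\gamma\cap D$ on $V_1$ and $V_2$, divided by $L(R)$ and $N^\beta$ respectively. For $x\in V_2$, let $\tr_x:V\to V$ translate $V_2$ by $x$, and $V_1$ by a point of $V_1$ nearest to $x$. This map preserves the free walks. Put $\square_x=\tr_x(V\cap[-\epsilon,\epsilon]^3)$ and $n_\epsilon=|\square_0\cap V_2|$.

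For a cube $Q$ of a grid of side $r$, define $Q^+$, $Q^\circ$ and $Q^-$ by moving its faces outwards by $r^2$, inwards by $r^2$ and inwards by $2r^2$. Call $Q$ \emph{typical} if $Q^+\subset D\setminus\{0\}$. For typical $Q$ and $i=1,2$ set
$$m^i_x=\nu_i(\square_x)\wedge1,\qquad M_Q^i=n_\epsilon^{-1}\sum_{x\in Q^-\cap V_2}m^i_x .$$
For other cubes put $M^i_Q=0$. Note that $M_Q^i\le\min\{\epsilon^{-3},2\nu_i(Q)\}$. We write $E_1$ and $E_2$ for expectations for the LERWs of $R^{-1}S$ and of SRW on $V_2$. By Proposition \ref{local} with $s=\epsilon$,
\begin{equation}\label{M2}
E_\psi[(M^i_Q)^2]\le4E_i[\nu_i(Q)^2]+\epsilon\qquad\text{if $\psi$ has type $i$ on }Q.
\end{equation}

\begin{lem}\label{grid}
The grid can be placed so that $E_i\sum_Q|\nu_i(Q)-M^i_Q|\le Cr^c$ for $i=1,2$. The expected mass outside the cubes $Q^-$, $Q$ typical, is then also at most $Cr^c$.
\end{lem}
\begin{proof}
Averaging over translations, place the grid so that the expected mass within $3r^2$ of its faces is $O(r)$ for both walks. By \eqref{cone}, outside probability $Cr^c$ the vertices in atypical cubes lie in two balls of radius $\sqrt r$. By \eqref{atoms} these balls carry little mass, and outside probability $C\epsilon^c$ no $m_x^i$ is truncated. Every remaining vertex belongs to $n_\epsilon(1+O(\delta))$ of the sets $\square_x$ in the sum for its cube. On the exceptional events, use Cauchy--Schwarz and $E_i\nu_i(D)^2\le C$.
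\end{proof}

\begin{prop}\label{key}
There is $\alpha\in[0,C]$, depending only on $p,R,N$ and the scales \eqref{scales}, with the following property. Let $Q$ be typical. Let $\psi_1,\psi_2$ agree outside $Q$, with $\psi_i$ of type $i$ on $Q$. Then for every function $Z$ of $\gamma|_{(Q^+)^c}$ with values in $[0,1]$,
$$\big|E_{\psi_1}[M^1_QZ]-\alpha E_{\psi_2}[M^2_QZ]\big|\le r^{10}.$$
\end{prop}

\subsection{Two lemmas on simple random walk}
\begin{lem}\label{loops}
Let $s\ll s'$. Suppose that the rule has type $2$ on $B(x,s')\setminus B(x,s)$, and delete the states of $V_1$ in this annulus. Then the loops in $D$ that meet $B(x,s)$ and leave $B(x,s')$ have measure at most $Cs/s'$. The same holds for SRW in the whole space.
\end{lem}
\begin{proof}
Define a kernel $\mathsf K$ on the outer vertex boundary of $B(x,2s)\cap V_2$ as follows: leave $B(x,s')$, then hit $B(x,s)$, then leave $B(x,2s)$. The measure in question is $\sum_{k\ge1}{\rm Tr}(\mathsf K^k)/k$. Fix a starting vertex $v_0$. The Harnack inequality for SRW gives $\mathsf K(v,v')\le C\mathsf K(v_0,v')$, and $\sum_{v'}\mathsf K(v_0,v')\le Cs/s'$. So ${\rm Tr}(\mathsf K^k)\le(Cs/s')^k$.
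\end{proof}

Let $\cH$ be the set of paths that have an $(s_3,s_2)$-quasi-loop or a $(2s_5,s_4/2)$-quasi-loop somewhere. Statement (K4) concerns a single segment through the origin. We need a version for functions of all visits to a small ball.

\begin{lem}\label{twosided}
Let $g\ge0$ be a function of $\zeta|_{B(0,s_6)}$ that vanishes unless $0\in\zeta$. There is $\bar g\ge0$ with the following property. Let $A\subset V_2$ be finite and simply connected, with $A\supset B(0,s_3/2)\cap V_2$, and let $\zeta$ be the LERW in $A$ between distinct points $v_\pm\in\partial A$. Then $P(0\in\zeta)\le C(s_3N)^{\beta-3}$, and
\begin{align*}
E[g;\zeta\notin\cH]&\le(1+s_3)\,\bar g\,P(0\in\zeta),\\
E[g]&\ge(1-s_3)\,\bar g\,P(0\in\zeta)-s_5\,\bar g\,N^{\beta-3}.
\end{align*}
\end{lem}
\begin{proof}
Let $h_\pm(z)$ be the probability that SRW from $z$ leaves $A$ at $v_\pm$, and write $h_\pm=h_\pm(0)$. Let $\mathcal Z$ be the total weight of the paths from $v_-$ to $v_+$ in $A$. The sum of $h_-(z)h_+(z)/\mathcal Z$ over $z\in B(0,s_3/4)$ is the expected number of visits of such a path to that ball. By the Harnack inequality it is at most $C(s_3N)^2$, and therefore
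\begin{equation}\label{hh}
h_-h_+/\mathcal Z\le C/(s_3N).
\end{equation}
Decompose a simple path through $0$ at the origin, and consider its backward arm $\pi$ until it leaves $B(0,s_3/8)$. By \eqref{ilerw}, (K1) and the Harnack inequality, $\pi$ has weight at most $Ch_-$ times its probability for the infinite LERW. The forward walk avoiding $\pi$ has weight at most $Ch_+\Es(\pi)$. By (K2),
\begin{equation}\label{onept}
\mathcal ZP(0\in\zeta)\le Ch_-h_+(s_3N)^{\beta-2}.
\end{equation}
With \eqref{hh} this gives the first claim.

Now let $\pi$ be the segment of $\zeta$ through $0$, extended in both directions until it first reaches the boundary of the lattice cube $[-s_4,s_4]^3$. Call $\pi$ \emph{separated} if its endpoints $z_\pm$ are at least $s_5$ apart. Define
$$\bar g=\sum_{\pi\text{ separated}}\mathfrak p(\pi)g(\pi).$$
Say that $\zeta$ \emph{returns} if $\zeta\setminus\pi$ meets $B(0,s_6)$. If it does not return, then $g(\zeta)=g(\pi)$. If $\zeta\notin\cH$, then $\pi$ is separated and $\zeta$ does not return. So (K4) gives the upper bound. It also gives the lower bound, once we show that for separated $\pi$,
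\begin{equation}\label{return}
P(\pi\subset\zeta,\ \zeta\text{ returns})\le Cs_6s_5^{-C}\,\mathfrak p(\pi)N^{\beta-3}.
\end{equation}

Let $e_\pm$ be the probability that SRW from $z_\pm$ reaches the boundary of the cube of radius $s_5/10$ about $z_\pm$ without returning to $\pi$. Put $w(\pi)=p(\pi)F(\pi)e_-e_+$, with SRW weights. By \eqref{weight}, the two arms outside $\pi$ have weight at most that of two independent walks from $z_\pm$ to $v_\pm$ avoiding $\pi$. On a return, one of them hits $B(0,s_6)$ after leaving its small cube. So the left side of \eqref{return} is at most
\begin{equation}\label{ret1}
Cw(\pi)\frac{s_6}{s_4}\,\frac{h_-h_+}{\mathcal Z}\le\frac{Cw(\pi)s_6}{s_4s_3N}.
\end{equation}

To bound $w(\pi)$, take the particular domain $A_0=B(0,s_3/2)\cap V_2$ and sum $\mathcal ZP(\pi\subset\zeta)$ over all its pairs $v_\pm$. By (K4) and \eqref{onept}, the sum is at most $C\mathfrak p(\pi)(s_3N)^{\beta-2}$. It is at least $p(\pi)F_{A_0}(\pi)$ times the probability that independent walks from $z_\pm$ leave $A_0$ avoiding $\pi$ and each other. Here $F_{A_0}(\pi)\ge cF(\pi)$ by Lemma \ref{loops}.

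Let $n_\pm$ be the outward normal of the large cube at $z_\pm$. From any point in the back half of the small cube, SRW leaves through the face in direction $n_\pm$ with probability at most $1/6$, by monotonicity in each coordinate. Since $\pi$ lies behind $z_\pm$, the walk conditioned to avoid $\pi$ leaves through that face with probability at least $1/6$. (This is the argument of \cite[Proposition 3.5]{Mas}.)

Call these exit points $z'_\pm$. The wedges
$$\{z:(z-z'_\pm)\cdot n_\pm\ge0,\ (z-z'_\pm)\cdot(z'_\pm-z'_\mp)\ge0\}$$
have at least a right angle. The $s_5/100$-neighborhood of each avoids $\pi$, the other neighborhood and the other small cube. The walks stay in these neighborhoods until they leave $A_0$ with probability at least $cs_5^C$, since each doubling of distance costs a constant factor. Hence $w(\pi)\le Cs_5^{-C}\mathfrak p(\pi)N^{\beta-2}$. With \eqref{ret1} this proves \eqref{return}.
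\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $D^\circ$ be the set of states in $D$ other than those of $V_1\cap Q^\circ$. Let $P^\circ$ be the law of $\gamma$ under $P_{\psi_2}$, restricted to the event that the chain visits none of the deleted states. It has the weights \eqref{weight} with $A=D^\circ$, and by \eqref{sheet} it differs negligibly from $P_{\psi_2}$. Fix $i\in\{1,2\}$.

\smallskip\emph{Step 1: reduction to a local functional of SRW.}
Let $\psi^*$ have type $i$ on $[-2\epsilon,2\epsilon]^3$ and type $2$ elsewhere. For $x\in Q^-\cap V_2$, let $\psi_x$ equal $\tr_x\psi^*\tr_x^{-1}$ on $\tr_xB(0,5\epsilon)$ and $\psi_2$ elsewhere. Define $P_x^\circ$ from $\psi_x$ as above, with $D_x^\circ=D^\circ\cup\tr_xB(0,5\epsilon)$.

Let $\omega$ and $\zeta$ be the outer and middle parts of $\gamma$ for the ball $B(x,24\epsilon)$. Put
$$q_x=P_{\psi_2}(\QL(x;25\epsilon,s_7/2))+\epsilon^{10}.$$
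By Proposition \ref{local}, the event $\zeta\not\subset B(x,s_7)$ has probability $O(q_x)$ under both $\psi_x$ and $\psi_2$. Off this event, $Z$ is a function of $\omega$. By Proposition \ref{ql}, $n_\epsilon^{-1}\sum_xq_x\le C\epsilon^b$.

Near $\square_x$, the rules $\psi_x$ and $\psi_i$ differ only at states outside $V_i$. By \eqref{sheet} we may redefine $\psi_x$ at those states at negligible cost. Proposition \ref{local}, with $W=(Q^+)^c\cup\square_x$ and $s=\epsilon/10$, then gives
\begin{equation}\label{st1}
E_{\psi_i}[m_x^iZ]=E_x^\circ[m_x^iZ]+O(\epsilon^{10}).
\end{equation}

Given $\omega$, the $P_x^\circ$-weight of $\zeta$ is proportional to $p(\zeta)F_{D_x^\circ\setminus\omega}(\zeta)$, where $p(\zeta)$ includes the two steps joining $\zeta$ to $\omega$. Let $u_x(\omega)\in[0,1]$ be the average of $m_x^i$ over the middle parts $\zeta\subset B(x,s_7)$, with the weights
$$p(\zeta)F_{(D_x^\circ\cap B(x,s_6/2))\setminus\omega}(\zeta).$$
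Put $u_x=0$ if there are no such middle parts or if $\gamma$ misses the ball. By Lemma \ref{loops}, the two sets of weights agree on these $\zeta$ up to a factor $1+O(s_7/s_6)$. By Lemma \ref{onecell}, the laws of $\omega$ under $P_x^\circ$ and $P^\circ$ differ negligibly. Together with \eqref{st1} this yields
$$E^\circ[u_xZ]=(1+O(s_7/s_6))E_{\psi_i}[m_x^iZ]+O(q_x).$$

When $\zeta\subset B(x,s_7)$, the outer part determines $\gamma$ up to $d_F$-distance $2s_7$. The coupling used for \eqref{st1} also controls $d_F$. So the same argument gives
$$E^\circ[u_x;\cH]\le2E_{\psi_i}[m_x^i;\ d_F(\gamma,\cH)\le3s_7]+O(q_x).$$
The event on the right has probability at most $Cs_3^b$, by Proposition \ref{ql}. Put $\widetilde M=n_\epsilon^{-1}\sum_xu_x$. Summing over $x$ and using \eqref{M2} and Cauchy--Schwarz, we obtain
\begin{equation}\label{st2}
E^\circ[\widetilde MZ]=E_{\psi_i}[M_Q^iZ]+O(r^{20}),\qquad E^\circ[\widetilde M;\cH]\le r^{20}.
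\end{equation}

Attribute $u_x$ to the first vertex $y$ of $\gamma$ in $B(x,24\epsilon)$. The definition of $u_x$ commutes with $\tr_x$, so under $P^\circ$,
\begin{equation}\label{attr}
u_x=\sum_{y\in B(x,24\epsilon)\cap V_2}g_{x-y}(\gamma-y).
\end{equation}
Here the $g_z$ are functions as in Lemma \ref{twosided}. They do not depend on $D$, $Q$ or the rules $\psi_1,\psi_2$. Put $\alpha_i=N^\beta n_\epsilon^{-1}\sum_z\bar g_z$.

\smallskip\emph{Step 2: averaging the functional.}
Fix $y\in V_2$ within $24\epsilon$ of $Q^-$. Now let $\omega$ be the outer part for $B(y,s_3)$, together with the first and last vertices $v_\pm$ of $\gamma$ in that ball. Let $\zeta$ be the part of $\gamma$ between $v_-$ and $v_+$. Let $A$ be the component of $y$ in $(V_2\cap B(y,s_1))\setminus\omega$. Both pieces of $\omega$ reach the outside of $B(y,s_1)$, so $A$ is simply connected.

On paths with $v_-\ne v_+$ and $\zeta\setminus\{v_\pm\}\subset A$, define the measure
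$$P'_y(\gamma)=P^\circ(\gamma)\,F_A(\zeta)/F_{D^\circ\setminus\omega}(\zeta).$$
Then $P_y'\le P^\circ$. By Lemma \ref{loops}, $P'_y\ge(1-Cs_2/s_1)P^\circ$ on $\{y\in\gamma\}\setminus\cH$. Under $P'_y$, the variable $Z$ is a function of $\omega$, and given $\omega$ the path $\zeta$ is a LERW of SRW in $A$ from $v_-$ to $v_+$.

Put $\Gamma_y(Z)=E'_y[Z;y\in\gamma]$. Lemma \ref{twosided} gives $\Gamma_y(Z)\le C(s_3N)^{\beta-3}$ and
\begin{align*}
E^\circ[g_z(\gamma-y)Z;\cH^c]&\le(1+r^{20})\,\bar g_z\Gamma_y(Z),\\
E^\circ[g_z(\gamma-y)Z]&\ge(1-r^{20})\,\bar g_z\Gamma_y(Z)-s_5\bar g_zN^{\beta-3}.
\end{align*}
Let $\Gamma_Q(Z)=N^{-\beta}\sum_{y\in Q^-}\Gamma_y(Z)$, which does not depend on $i$. Sum the last two bounds according to \eqref{attr}. The points $y$ within $24\epsilon$ of $\partial Q^-$ contribute at most $C\alpha_i\epsilon s_3^{-3}$. With \eqref{st2}, and since $E_{\psi_i}M_Q^i\le C$, we get
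\begin{equation}\label{st3}
\big|E_{\psi_i}[M^i_QZ]-\alpha_i\Gamma_Q(Z)\big|\le C(1+\alpha_i)r^{20}\qquad(i=1,2).
\end{equation}

\smallskip\emph{Step 3: the constants.}
Take $D=\DD$, $Z=1$ and $\psi_2$ of type $2$ everywhere. Sum \eqref{st3} over the typical cubes of the grid in Lemma \ref{grid}. The comparison of $P'_y$ with $P^\circ$ gives
$$\sum_Q\Gamma_Q(1)=E_2\nu_2(\DD)+O(r^c),$$
which is of order $1$ by (K2). By Proposition \ref{local} and Lemma \ref{grid}, $\sum_QE_{\psi_i}M^i_Q=E_i\nu_i(\DD)+O(r^c)$. So $\alpha_2=1+O(r^c)$ and $\alpha_1\le C$. Now \eqref{st3} proves the proposition with $\alpha=\alpha_1/\alpha_2$.\qed

\section{Convergence in the natural parametrization}\label{s7}
Write $\theta=\theta(R)$ and $\gamma=\gamma_R^D$, and let $\gamma'$ be the LERW of SRW on $V_2$ in $D$. The scales \eqref{scales}, and hence $\alpha$, can be chosen to be the same for finitely many domains together with all the balls $\lambda\DD$, $1\le\lambda\le2$.

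\subsection{Exchanging the walks}
\begin{prop}\label{compare}
There is a coupling in which, with probability at least $1-C\theta^c$, some matching of $\gamma$ and $\gamma'$ satisfies
$$|\gamma(i)-\gamma'(j)|+\big|i/L(R)-\alpha j/N^\beta\big|\le C\theta^c$$
for all its pairs $(i,j)$. Consequently,
\begin{equation}\label{means}
E_1\nu_1(D)=\alpha E_2\nu_2(D)+O(\theta^c).
\end{equation}
\end{prop}
\begin{proof}
Use the grid of Lemma \ref{grid}. List the cubes $Q_1,\dots,Q_n$ that meet $D$, one parity class after another. Let $\psi^k$ have type $2$ on $Q_1\cup\dots\cup Q_k$ and type $1$ elsewhere. We construct a Markov chain
$$\gamma^0\to O_1\to O_1'\to\gamma^1\to O_2\to O_2'\to\dots\to\gamma^n$$
in which $\gamma^k$ has law $P_{\psi^k}$. Let $O_k$ be the restriction of $\gamma^{k-1}$ to $(Q_k^+)^c$. Let $O'_k$ have the law of the same restriction under $P_{\psi^k}$, maximally coupled with $O_k$. Sample $\gamma^k$ from its conditional law given this restriction. By Proposition \ref{local}, $P(O_k\ne O'_k)\le C\epsilon^{10}$. We take $\gamma'=\gamma^n$ and, outside negligible probability, $\gamma=\gamma^0$.

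Put $U_k=M^1_{Q_k}(\gamma^{k-1})$ and $U_k'=\alpha M^2_{Q_k}(\gamma^k)$. Write $E[U_k\mid O_k]=\varphi_k(O_k)$ and $E[U'_k\mid O'_k]=\varphi'_k(O'_k)$. These functions are bounded by $C\epsilon^{-3}$. Proposition \ref{key}, with $Z=1\{\varphi_k>\varphi_k'\}$ and with $1-Z$, gives
$$E|\varphi_k(O_k)-\varphi'_k(O'_k)|\le Cr^{10}.$$

By the Markov property, the variables $U'_k-\varphi'_k(O'_k)$ are martingale differences. By the Markov property of the reversed chain, the variables $U_k-\varphi_k(O_k)$ are martingale differences in decreasing order of $k$. By \eqref{M2} and \eqref{atoms}, the variances in each family sum to at most $Cr^{2-2a}$. So for every deterministic set $J$ of indices,
\begin{equation}\label{mart}
E\Big|\sum_{k\in J}(U_k-U'_k)\Big|\le Cr^{1-a}.
\end{equation}

Suppose that $O_k=O_k'$ for all $k$. Then \eqref{frechet} gives $d_F(\gamma,\gamma')\le Cr$. The vertices counted by $M^i_{Q_k}$ lie in no $Q_l^+$ with $l\ne k$, so they change only at step $k$. Thus $U_k=M^1_{Q_k}(\gamma)$ and $U'_k=\alpha M^2_{Q_k}(\gamma')$.

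Group the cubes into larger cubes $\mathcal Q$ whose side $h$ is a small power of $r$. By \eqref{mart}, Lemma \ref{grid} and Markov's inequality, outside probability $Ch$,
\begin{equation}\label{coarse}
\sum_{\mathcal Q}|\nu_1(\mathcal Q)-\alpha\nu_2(\mathcal Q)|\le h.
\end{equation}
Here $\nu_1$ belongs to $\gamma$ and $\nu_2$ to $\gamma'$. Let $h'$ be a small power of $h$. By Proposition \ref{ql} and \eqref{atoms}, outside probability $Ch^c$ neither path has a $(4h,h')$-quasi-loop, and every ball of radius $2h'$ has mass at most $h^c$ for both measures.

Let $(i,j)$ be a pair in a matching that realizes $d_F\le Cr$. Let $A$ be the union of the cubes $\mathcal Q$ that meet $\gamma[0,i]$. Every point of $A$ is within $3h$ of $\gamma'[0,j]$. In the absence of quasi-loops, the vertices of $\gamma'$ in $A$ after time $j$ therefore lie in $B(\gamma'(j),2h')$. By \eqref{coarse},
$$i/L(R)\le\nu_1(A)\le\alpha\nu_2(A)+h\le\alpha j/N^\beta+Ch^c.$$
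The reverse inequality follows by exchanging the roles of the paths. Finally, \eqref{means} follows from the last pair of the matching and the $L^2$ bounds of Proposition \ref{mom}.
\end{proof}

\subsection{The time scale}
\begin{lem}\label{scale}
There is $M_0$ such that $\ell(M_0R)\ge cL(R)$ for all large $R$.
\end{lem}
\begin{proof}
Suppose that $S$ does not return to $B(0,3R)$ after leaving $B(0,M_0R)$. Then every vertex of the infinite LERW in $B(0,3R)$ belongs to the LERW in $B(0,M_0R)$. Choose $M_0$ so that a return has less than half the probability in Lemma \ref{lower}. Then
\begin{equation}\label{rec}
\ell(M_0R)\ge cL(R')\qquad\text{for every large record }R'\le R.
\end{equation}

Fix a large $M$, and let $R$ be a record that is large in terms of $M$. Apply \eqref{means} to $M_0\DD$ and $M\DD$, with the same $\alpha$. By (K2) and \eqref{rec}, the first domain gives $\alpha\ge c$. The second then gives $\ell(MR)\ge cM^\beta L(R)$, with $c$ independent of $M$. But $\ell(MR)\le CL(MR)$ by Proposition \ref{mom}. Since $a>2-\beta$, we can choose $M$ so that
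$$f^*(MR)\ge cM^{\beta-2+a}f^*(R)\ge4f^*(R).$$
Thus $(R,MR]$ contains a record at which $f^*$ is at least twice $f^*(R)$.

Start from a large record, which exists by Lemma \ref{records}, and iterate. Every interval $[R/M,R]$ with $R$ large then contains a record $R'$. Since $e$ is nonincreasing, $L(R)\le M^2L(R')$. Now use \eqref{rec}.
\end{proof}

From now on we include $M_0\DD$ among our domains. Then \eqref{means} gives
\begin{equation}\label{alpha}
c\le\alpha\le C,\qquad\frac{\ell(\lambda R)}{L(R)}=\alpha\,\frac{\ell_0(\lambda N)}{N^\beta}+O(\theta^c)\quad(1\le\lambda\le2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{length}]
By \eqref{alpha}, $\ell(\lambda R)/\ell(R)=\ell_0(\lambda N)/\ell_0(N)+O(\theta^c)$, uniformly in $N\ge R$. Letting $N\to\infty$ and using (K2) gives \eqref{ratio}. Only balls are involved, so the exponent is absolute.

It follows that $\log(\ell(R)/R^\beta)$ converges if $\sum_k\theta(2^k)^c<\infty$, with error $O(\sum_{k\ge0}\theta(2^kR)^c)$. The logarithmic moment gives $\theta(R)=O((\log R)^{-K})$, which suffices when $cK>1$. A moment of order $2+u$ gives $\theta(R)=O(R^{-u})$.
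\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{iff}}
We first transfer the modulus of continuity (K3) to $D$.

\begin{lem}\label{modulus}
Let $\delta\ll s$. Outside probability $Cs^c$, every subpath of $\gamma'$ with fewer than $s^KN^\beta$ steps has diameter at most $Cs^c$.
\end{lem}
\begin{proof}
Let $x$ be a point of an $s$-grid with $B(x,100s)\subset D$, and let $v\in B(x,s)$. Until it leaves $B(x,4s)$, the LERW from $v$ in $D$ has bounded density with respect to the LERW from $v$ in $v+\DD$. This follows from \eqref{weight}, as in \cite[Section 4]{Mas}. Apply (K3) to its part between the exits from $B(x,2s)$ and $B(x,4s)$, and use Lemma \ref{last}. Outside probability $Cs$, whenever $\gamma'$ meets such a ball $B(x,s)$, it makes at least $s^KN^\beta$ steps in $B(x,5s)$.

Let $s'$ be a small power of $s$. Outside probability $Cs^c$, $\gamma'$ has no $(5s,s')$-quasi-loop, and by \eqref{cone} all its vertices within $200s$ of $\partial D$ are within $s'$ of its end. A subpath of diameter at least $20s'$ contains a vertex at distance at least $2s'$ from its own two ends and from the end of $\gamma'$. This vertex lies in one of the balls $B(x,s)$ above, and all visits of $\gamma'$ to $B(x,5s)$ belong to the subpath.
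\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta'_N(t)=\gamma'(\ell_0(N)t)$. Combine Proposition \ref{compare} with \eqref{alpha} and Markov's inequality for the total length. Outside probability $C\theta^c$, matched vertices are within $C\theta^c$ of each other and satisfy $|i/\ell(R)-j/\ell_0(N)|\le C\theta^c$. In particular the two durations differ by at most $C\theta^c$. Lemma \ref{modulus}, with $s$ a small power of $\theta$, turns these errors in time into errors in position. Hence
\begin{equation}\label{final}
d_P(\eta_R^D,\eta'_N)\le C\theta(R)^c\qquad\text{for all }N\ge R.
\end{equation}

Taking $S$ to be SRW shows that the laws of $\eta'_N$ are Cauchy. Identify a curve with its duration and its linear reparametrization on $[0,1]$. Such pairs lie in a complete separable space, so the laws converge to that of some $\eta^D$. Its duration is almost surely positive by Lemma \ref{modulus}. For $D=\DD$, the limit is identified by \cite{LS,HTLS}. Let $N\to\infty$ in \eqref{final}.
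\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
A moment of order greater than two makes $\theta$ decay polynomially, and Theorem \ref{main} applies.

Conversely, the exit time $T$ of $S$ from $B(0,R)$ has mean at least $R^2$, by Wald's identity. So $S$ exits by a step longer than $4R$ with probability $E[T]P(|\xi|>4R)\ge R^2P(|\xi|>4R)$. On this event $\eta_R^\DD$ ends outside $B(0,3)$, whereas $\eta^\DD$ lies in $\overline\DD$. Thus
$$d_P(\eta_R^\DD,\eta^\DD)\ge R^2P(|\xi|>4R),$$
and a polynomial rate forces a moment of order greater than two.
\end{proof}

\section{The infinite loop-erased random walk}\label{s8}
\begin{proof}[Proof of Theorem \ref{infinite}]
For SRW the limit exists by \cite{LS,HTLS}. Fix a time $t$ and $\kappa>0$. Choose $A>1$ so that, for large $R$, the infinite curve for SRW stays in $B(0,A-1)$ until time $t+1$ with probability at least $1-\kappa$.

By (K1), choose $M$ so that each of the two rescaled walks returns to $B(0,A)$ after leaving $M\DD$ with probability at most $\kappa$. Without such a return, the infinite LERW and the LERW in $M\DD$ agree until they leave $B(0,A)$.

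By Theorem \ref{main} for $M\DD$, the two finite curves can be coupled so that their distance tends to $0$ in probability. So the two infinite curves can be coupled to be within $o(1)$ of each other on $[0,t]$, outside probability $3\kappa+o(1)$. Let $\kappa\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Cai} G. Cai. The Brownian loop-catcher. arXiv:2607.18070.
\bibitem{CCLS} G. Cai, D. A. Croydon, X. Li and D. Shiraishi. Universality of loop-erased random walks, uniform spanning trees and random walk loop-catchers in three dimensions. arXiv:2612.24071.
\bibitem{CM} M. Cranston and T. Mountford. An extension of a result of Burdzy and Lawler. \emph{Probab. Theory Related Fields} 89 (1991).
\bibitem{HTLS} S. Hern\'andez-Torres, X. Li and D. Shiraishi. Sharp one-point estimates and Minkowski content for the scaling limit of three-dimensional loop-erased random walk. arXiv:2403.07256.
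\bibitem{JV} F. Johansson Viklund. Convergence rates for loop-erased random walk and other Loewner curves. \emph{Ann. Probab.} 43 (2015).
\bibitem{Koz} G. Kozma. The scaling limit of loop-erased random walk in three dimensions. \emph{Acta Math.} 199 (2007).
\bibitem{Law80} G. F. Lawler. A self-avoiding random walk. \emph{Duke Math. J.} 47 (1980).
\bibitem{LawL} G. F. Lawler. Topics in loop measures and the loop-erased walk. \emph{Probab. Surv.} 15 (2018).
\bibitem{Law2} G. F. Lawler. The infinite two-sided loop-erased random walk. \emph{Electron. J. Probab.} 25 (2020). arXiv:1802.06667.
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32 (2004).
\bibitem{LVer} G. F. Lawler and B. Vermesi. Fast convergence to an invariant measure for non-intersecting 3-dimensional Brownian paths. \emph{ALEA} 9 (2012). arXiv:1008.4830.
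\bibitem{LVik} G. F. Lawler and F. Viklund. Convergence of loop-erased random walk in the natural parameterization. \emph{Duke Math. J.} 170 (2021).
\bibitem{LS} X. Li and D. Shiraishi. Convergence of three-dimensional loop-erased random walk in the natural parametrization. arXiv:1811.11685.
\bibitem{LS1} X. Li and D. Shiraishi. One-point function estimates for loop-erased random walk in three dimensions. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{LSH} X. Li and D. Shiraishi. The H\"older continuity of the scaling limit of three-dimensional loop-erased random walk. \emph{Electron. J. Probab.} 27 (2022).
\bibitem{LPS} R. Lyons, Y. Peres and O. Schramm. Markov chain intersections and the loop-erased walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).
\bibitem{Mas} R. Masson. The growth exponent for planar loop-erased random walk. \emph{Electron. J. Probab.} 14 (2009).
\bibitem{SS} A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. \emph{Probab. Theory Related Fields} 172 (2018).
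\bibitem{Shi} D. Shiraishi. Growth exponent for loop-erased random walk in three dimensions. \emph{Ann. Probab.} 46 (2018).
\bibitem{Spi} F. Spitzer. \emph{Principles of Random Walk}, 2nd edition. Springer, 1976.
\end{thebibliography}
\end{document}
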